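\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\hX}{\widehat X}

\title[Conformal fill-ins of hyperbolic three-manifolds]{A sharp volume inequality and an obstruction for conformal fill-ins of negative Yamabe type}
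\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X^4,g_+)$ be an oriented Poincar\'e--Einstein manifold whose conformal infinity is an incompressible closed hyperbolic three-manifold $(M,h)$. With no further assumption on the topology or curvature of $X$, we prove that the renormalized volume satisfies
\[
 V(X,g_+)\ \ge\ \frac{3\pi}{32}\int_M|g^{(3)}|^2\,dv_h\ \ge\ 0,
\]
where $g^{(3)}$ is the nonlocal Fefferman--Graham coefficient, and that $V=0$ only for Fuchsian manifolds. It follows that $2\chi(X)\ge 3|\sign(X)+\eta(M,h)|$. This is a sharp topological obstruction to conformal fill-ins of negative Yamabe type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X^{n+1}$ be the interior of a compact connected manifold $\overline X$ with boundary $M^n$. A Poincar\'e--Einstein metric on $X$ is a metric $g_+$ with $\Ric_{g_+}=-ng_+$ such that $\bar g=\rho^2g_+$ is a smooth metric on $\overline X$ for a defining function $\rho$. It induces a conformal class $[h]$ on $M$, and we call $(X,g_+)$ a fill-in of $(M,[h])$. The fill-in problem is to decide which pairs $(X,[h])$ occur.

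On a collar of $M$ there is no obstruction, by Fefferman--Graham \cite{FG} and Gursky--Sz\'ekelyhidi \cite{GS}. The global problem is best understood when the Yamabe constant $Y(M,[h])$ is positive. Graham and Lee \cite{GL} filled the classes near the round sphere. Following work of Anderson \cite{And08} and Chang--Ge \cite{CG}, Loren \cite{Lor} and Mazurowski--Wang--Yao--Zhou \cite{MWYZ} recently filled the positive classes on $\mathbb S^3$ by metrics on the ball. Obstructions were found by Witten--Yau \cite{WY}, Gursky--Han \cite{GH} and Gursky--Han--Stolz \cite{GHS}. The last two rest on transferring positivity from $M$ to $\overline X$. The sharp form of this transfer was conjectured by Chang and proved by Wu \cite{Wu}; here $Y_1$ is the type-I Escobar--Yamabe constant.

\begin{theoremletter}[Wu]
If $Y(M,[h])>0$, then every fill-in satisfies
\[
 \frac{Y_1(\overline X,M,[\bar g])}{Y_1(\mathbb S^{n+1}_+,\mathbb S^n)}
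 \ge\left(\frac{Y(M,[h])}{Y(\mathbb S^n)}\right)^{\frac n{n+1}},
\]
and equality characterizes hyperbolic space.
\end{theoremletter}

None of these obstructions applies when $Y(M,[h])<0$. In that case the boundary may be disconnected and the interior may be very large. We look for a sharp comparison inequality that does apply, in dimension $n+1=4$.

In the geodesic normal form associated with $h$,
\begin{equation}\label{eq:FG}
 g_+=r^{-2}(dr^2+h_r),\qquad h_r=h-r^2P_h+r^3g^{(3)}+O(r^4).
\end{equation}
Here $P_h$ is the Schouten tensor, and the trace-free tensor $g^{(3)}$ is not locally determined by $h$. The renormalized volume $V(X,g_+)$ is the constant term in the expansion of $\vol(\{r>\varepsilon\})$; see \cite{Gra}. Anderson's formula \cite{And01} reads
\begin{equation}\label{eq:GB}
 8\pi^2\chi(X)=\int_X\bigl(|W^+|^2+|W^-|^2\bigr)\,dv+6V(X,g_+),
\end{equation}
where $W^\pm$ are regarded as endomorphisms of $\Lambda^\pm$. Thus a \emph{lower} bound for $V$ restricts the topology of $X$. The Bishop--Gromov and Heintze--Karcher inequalities bound volumes from above, so they go in the wrong direction.

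The basic examples of negative type are the \emph{Fuchsian} manifolds. These are
\[
 (N\times\mathbb R,\ dt^2+\cosh^2t\;h),
\]
with $(N,h)$ closed and hyperbolic, together with their quotients by $(x,t)\mapsto(\iota x,-t)$, where $\iota$ is a free isometric involution of $N$. We call a component of $M$ \emph{incompressible} if its fundamental group injects into $\pi_1(X)$. In dimension three, where every fill-in is hyperbolic, the following is known \cite{BBB,VP}.

\begin{theoremletter}[Bridgeman--Brock--Bromberg, Vargas Pallete]\label{thm:BBB}
Normalize the renormalized volume of convex cocompact hyperbolic three-manifolds so that it vanishes on Fuchsian manifolds. Then it is nonnegative whenever the boundary is incompressible.
\end{theoremletter}

Theorem \ref{thm:BBB} belongs to the theory of Kleinian groups, whose tools are not available for Einstein metrics with nonzero Weyl tensor. Our main result is that its conclusion nevertheless holds in dimension four.

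\begin{theorem}\label{thm:main}
Let $(X^4,g_+)$ be an oriented Poincar\'e--Einstein manifold with conformal infinity $(M,[h])$. Suppose that $h$ has sectional curvature $-1$ and that every component of $M$ is incompressible. Then
\begin{equation}\label{eq:main}
 V(X,g_+)\ \ge\ \frac{3\pi}{32}\int_M|g^{(3)}|_h^2\,dv_h .
\end{equation}
In particular $V(X,g_+)\ge0$. Moreover, $V(X,g_+)=0$ if and only if $(X,g_+)$ is Fuchsian.
\end{theorem}

We do not assume that $X$ is homotopy equivalent to a hyperbolic four-manifold, or maps to one with nonzero degree. So the method of Besson--Courtois--Gallot \cite{BCG} does not apply directly.

Let $\sign(X)$ be the signature of $\overline X$, and let $\eta(M,h)$ be the eta invariant of the odd signature operator \cite{APS}.

\begin{theorem}\label{thm:HT}
Under the hypotheses of Theorem \ref{thm:main},
\begin{equation}\label{eq:HT}
 2\chi(X)-3\,|\sign(X)+\eta(M,h)|\ \ge\ \frac{9}{64\pi}\int_M|g^{(3)}|_h^2\,dv_h .
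\end{equation}
The left side vanishes if and only if $(X,g_+)$ is Fuchsian.
\end{theorem}

\begin{corollary}\label{cor:examples}
Let $N$ be a closed connected oriented hyperbolic three-manifold.
\begin{enumerate}
\item The manifold $N$ bounds infinitely many compact four-manifolds on which its hyperbolic conformal class has no fill-in.
\item Let $Z^4$ be closed, connected and oriented, with $2\chi(Z)-4<3|\sign(Z)|$; for example, $Z=\mathbb{CP}^2$, $K3$ or $T^4$. Then $(N\times\mathbb R)\#Z$ has no Poincar\'e--Einstein metric with hyperbolic conformal infinity.
\item A fill-in as in Theorem \ref{thm:main} with $\chi(X)\le0$ is Fuchsian.
\end{enumerate}
\end{corollary}

Controlling $g^{(3)}$ by the boundary metric is a central difficulty in the compactness theory \cite{CG}. Our proof gives an explicit bound of this kind, an analogue of the Kraus--Nehari bound for the Schwarzian derivative. It makes no assumption on the other boundary components.

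\begin{theorem}\label{thm:Neumann}
Let $(X^4,g_+)$ be an oriented Poincar\'e--Einstein manifold. Let $N$ be an incompressible component of its boundary on which $h$ has sectional curvature $-1$. Then
\[
 \int_N|g^{(3)}|_h^2\,dv_h\ \le\ \frac{16}9\Bigl(1-\bigl(\tfrac23\bigr)^{3/2}\Bigr)\vol(N,h)\ <\ \vol(N,h).
\]
\end{theorem}

\begin{remark}
The inequalities $V\ge0$ and $2\chi\ge3|\sign+\eta|$ are sharp. We do not claim that the constants involving $g^{(3)}$ are optimal. Our results concern the hyperbolic conformal class and incompressible boundaries. They do not answer Anderson's question \cite{And08} whether every conformal class on $\mathbb S^3$, of either sign, has a fill-in on the ball.
\end{remark}

We now outline the proof. Fix a component $N$ of $M$, and pass to the cover of $X$ with fundamental group $\pi_1(N)$. For $H=3\tanh\tau\in(0,3)$, we minimize
\[
 \operatorname{Area}(\partial E)+H\cdot(\text{renormalized volume of }E)
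\]
over neighborhoods $E$ of the end belonging to $N$. The boundary $\Sigma_H$ of a minimizer is a closed three-manifold of unknown topology, but it maps to $N$ with degree one. Perelman's work therefore bounds its Yamabe constant from above.

We use a Yamabe minimizer $\psi$ of $\Sigma_H$ as the normal speed in the second variation formula. Together with the elementary inequality
\[
 9\psi^2-6\psi\le2\psi^6+1,
\]
this shows that
\[
 m=\cosh\tau\,\bigl(\operatorname{Area}(\Sigma_H)-\vol(N)\cosh^3\tau\bigr)
\]
is nondecreasing. This monotonicity is the main new point. The limit of $m$ at infinity is $-\frac9{16}\int_N|g^{(3)}|^2$, and integration bounds the volume outside $\Sigma_H$ from below. Finally, an exchange argument shows that the minimizing regions embed disjointly in $X$.

Several ingredients have earlier sources. The functional is of the type used by Witten--Yau \cite{WY} and in Gromov's $\mu$-bubbles \cite{Gro}. Differential inequalities for isoperimetric profiles go back to Bavard--Pansu \cite{BP} and Bray \cite{Bray}. Brendle--Chodosh \cite{BC} used the Hawking mass to bound renormalized volumes of three-manifolds. Cai--Galloway \cite{CaiG} used the Yamabe invariant to bound the area of a stable hypersurface. The exchange argument follows Freedman--Hass--Scott \cite{FHS}.

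Section \ref{sec:prelim} contains the expansions at infinity and the facts we need from dimension three. Section \ref{sec:profile} solves the minimization problem, and Section \ref{sec:mono} proves the monotonicity. The results above are proved in Section \ref{sec:proof}.

\section{Hyperbolic ends and the Yamabe invariant}\label{sec:prelim}

In Sections \ref{sec:prelim}--\ref{sec:mono}, $(X,g_+)$ and $N$ are as in Theorem \ref{thm:Neumann}. Put
\[
 v=\vol(N,h),\qquad k=g^{(3)},\qquad K=\int_N|k|^2\,dv_h .
\]
Define $t$ by $r=2e^{-t}$. For large $t_0>0$, the end belonging to $N$ is $N\times[t_0,\infty)$, with metric $dt^2+g_t$. For $T\ge t_0$ write $U_T=N\times[T,\infty)$, and let $a(T)$ be the area of $N\times\{T\}$.

\begin{lemma}\label{lem:end}
On $U_{t_0}$ we have $\Delta t=3\tanh t+\xi$ with $0\le\xi\le Ce^{-6t}$. Moreover,
\begin{equation}\label{eq:area}
 a(t)=v\cosh^3t-\tfrac34Ke^{-3t}+O(e^{-4t}).
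\end{equation}
\end{lemma}

\begin{proof}
Since $P_h=-\frac12h$, \eqref{eq:FG} shows that the shape operator of the level sets of $t$ is
\[
 S=I-\tfrac r2h_r^{-1}\partial_rh_r=\bigl(1-\tfrac12r^2\bigr)I-\tfrac32r^3k+O(r^4).
\]
Also $\tanh t=1-\frac12r^2+O(r^4)$. Hence $\xi=O(e^{-4t})$, and the trace-free part of $S$ satisfies
\[
 |S^\circ|^2=144e^{-6t}|k|^2+O(e^{-7t}).
\]
The Riccati equation $\partial_t(\Delta t)=3-\frac13(\Delta t)^2-|S^\circ|^2$ becomes
\[
 \partial_t(\xi\cosh^2t)=-\bigl(|S^\circ|^2+\tfrac13\xi^2\bigr)\cosh^2t .
\]
Integrating from infinity gives $\xi\ge0$ and $\xi=36e^{-6t}|k|^2+O(e^{-7t})$. The area element of $g_t$ is therefore
\[
 \cosh^3t\,\exp\Bigl(-\int_t^\infty\xi\Bigr)dv_h
 =\cosh^3t\,\bigl(1-6e^{-6t}|k|^2+O(e^{-7t})\bigr)dv_h ,
\]
which gives \eqref{eq:area}.
\end{proof}

Set
\[
 \omega(T)=\int_0^T\cosh^3t\,dt=\sinh T+\tfrac13\sinh^3T .
\]
This is a combination of odd powers of $e^T$, so its expansion in $r$ has no constant term. Hence, when $h$ is hyperbolic on all of $M$,
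\begin{equation}\label{eq:V}
 V(X,g_+)=\lim_{T\to\infty}\bigl(\vol(X_T)-\vol(M,h)\,\omega(T)\bigr).
\end{equation}
Here $X_T$ is obtained from $X$ by deleting $\{t\ge T\}$ from every end.

We use the following consequence of Perelman's work \cite[Section 8]{Per}; see \cite[Section 93]{KL} and \cite{And06,AIL}. Let $\sigma(\Sigma)$ denote the supremum of the Yamabe constants of all conformal classes on $\Sigma$. Let $\|\Sigma\|$ be the simplicial volume, and let $v_3$ be the volume of a regular ideal tetrahedron.

\begin{theoremletter}[Perelman]\label{thm:Per}
If $\Sigma^3$ is closed, connected and oriented, and $\|\Sigma\|>0$, then $\sigma(\Sigma)=-6\,(v_3\|\Sigma\|)^{2/3}$.
\end{theoremletter}

\begin{lemma}\label{lem:Yamabe}
Let $(\Sigma^3,\gamma)$ be closed and oriented, possibly disconnected, with a map of nonzero degree to $N$. For each $B>0$ there is a smooth function $\psi\ge0$ on $\Sigma$ such that
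\[
 \int_\Sigma\psi^6=B,\qquad
 \int_\Sigma\bigl(8|\nabla\psi|^2+R_\gamma\psi^2\bigr)\le-6\,v^{2/3}B^{1/3}.
\]
\end{lemma}

\begin{proof}
Some component $\Sigma_0$ maps to $N$ with nonzero degree. By Gromov and Thurston \cite{Gro82}, $v_3\|\Sigma_0\|\ge v_3\|N\|=v$. Theorem \ref{thm:Per} then gives $Y(\Sigma_0,[\gamma])\le-6v^{2/3}$. Take $\psi$ to be a suitably scaled Yamabe minimizer on $\Sigma_0$, and zero on the other components.
\end{proof}

\section{The area--volume profile of an end}\label{sec:profile}

Let $\pi:\hX\to X$ be the cover associated with the subgroup $\pi_1(N)$. The end $U_{t_0}$ lifts isometrically to $\hX$, and we use the same notation for this lift. Since $g_+$ is conformally compact, $\hX$ is complete, with bounded curvature and positive injectivity radius. Since $N$ is aspherical and $\pi_1(\hX)=\pi_1(N)$, there is a continuous map
\begin{equation}\label{eq:map}
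 \Phi:\hX\longrightarrow N
\end{equation}
whose restriction to $N\times\{T\}$ is homotopic to the identity.

Call $E\subset\hX$ \emph{admissible} if it has finite perimeter $P(E)$ and, for some $T$, it contains $U_T$ and $\vol(E\setminus U_T)<\infty$. By \eqref{eq:area}, the limit
\[
 \cV(E)=\lim_{T\to\infty}\bigl(\vol(E\setminus U_T)-v\,\omega(T)\bigr)
\]
exists. For $0<H<3$ define
\[
 F_H(E)=P(E)+H\cV(E),\qquad \cA(H)=\inf_{E\text{ admissible}}F_H(E).
\]

\begin{lemma}\label{lem:exist}
The infimum is attained. For every minimizer $E$, the boundary $\Sigma=\partial E$ is a smooth closed hypersurface, $E\setminus U_{t_0}$ is bounded, and $\Phi|_\Sigma$ has degree $\pm1$. The function $\cA$ is concave.
\end{lemma}

\begin{proof}
Choose $T\ge t_0$ with $3\tanh T>H$, so that $\Delta t>H$ on $U_T$. The divergence theorem for $\nabla t$ on $U_T\setminus E$ gives
\[
 F_H(E\cup U_T)\le F_H(E)-\int_{U_T\setminus E}(\Delta t-H)\le F_H(E).
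\]
So we may take a minimizing sequence of sets containing $U_T$. On such sets, $F_H$ differs by a constant from $P(E)+H\vol(E\setminus U_T)$. This quantity is nonnegative and lower semicontinuous in $L^1_{\rm loc}$. Compactness for sets of bounded perimeter now yields an admissible minimizer.

Any minimizer $E$ minimizes $F_H$ under all compactly supported changes. As $\dim\hX=4$, the standard regularity theory \cite{Mag,Mor} shows that $\Sigma$ is smooth, after changing $E$ on a null set. The density estimates and bounded geometry give a uniform positive lower bound for the area of $\Sigma$ in unit balls centered on $\Sigma$. Since $P(E)<\infty$, $\Sigma$ is compact.

Now take $T$ so large that $U_T$ lies in the interior of $E$. A point of $E\setminus U_T$ far from $\Sigma\cup(N\times\{T\})$ is the center of a unit ball contained in $E\setminus U_T$. Such balls have volume bounded below, and $E\setminus U_T$ has finite volume, so it is bounded. Its closure is a compact cobordism from $\Sigma$ to $N\times\{T\}$, which gives the degree.

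Finally, $\cA$ is finite and is an infimum of affine functions of $H$, so it is concave.
\end{proof}

From now on we write
\begin{equation}\label{eq:notation}
 H=3\tanh\tau,\qquad \kappa=1-\tfrac19H^2=\sech^2\tau,\qquad B=v\cosh^3\tau=v\kappa^{-3/2}.
\end{equation}
The profile of the Fuchsian model is $\cA_0(H)=B-Hv\,\omega(\tau)$. Since $dH=3\kappa\,d\tau$,
\begin{equation}\label{eq:model}
 \cA_0'=-v\,\omega(\tau),\qquad \cA_0-H\cA_0'=B,\qquad 9\kappa\,\cA_0''=-3B,
\end{equation}
where primes denote derivatives in $H$. We study the defect
\[
 \cD=\cA-\cA_0 .
\]

\begin{lemma}\label{lem:asymp}
As $\tau\to\infty$, we have $\cD=-\frac32Ke^{-3\tau}+O(e^{-4\tau})$.
\end{lemma}

\begin{proof}
By \eqref{eq:area},
\[
 \cV(U_\tau)=-v\,\omega(\tau)+\int_\tau^\infty\bigl(a(t)-v\cosh^3t\bigr)dt
 =-v\,\omega(\tau)-\tfrac14Ke^{-3\tau}+O(e^{-4\tau}).
\]
Hence $F_H(U_\tau)=\cA_0(H)-\frac32Ke^{-3\tau}+O(e^{-4\tau})$. Since $\cA(H)\le F_H(U_\tau)$, it suffices to prove
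\begin{equation}\label{eq:lower}
 \cA(H)\ge F_H(U_\tau)-O(e^{-7\tau}).
\end{equation}
We do this with an approximate calibration.

There is a universal $c>0$ such that, for $0\le t\le\tau$,
\[
 3\tanh\tau-3\tanh t\ge c\,e^{-2t}\min\{1,\tau-t\}.
\]
Increase $t_0$ so that $3-\Delta t\ge e^{-2t}$ on $U_{t_0}$ and $Ce^{-4t_0}<c$, with $C$ as in Lemma \ref{lem:end}. For small $\epsilon>0$, define $t_1$ by $e^{-5(t_1-t_0)/2}=\epsilon$, and put
\[
 y(t)=\frac{e^{-5(t-t_0)/2}-\epsilon}{1-\epsilon}\quad\text{on }[t_0,t_1],
 \qquad y=0\quad\text{on }[t_1,\infty).
\]
Let $Z=(1-y)\nabla t$ on $U_{t_0}$, and $Z=0$ elsewhere. This is a Lipschitz vector field on $\hX$ with $|Z|\le1$. For $t_0<t<t_1$,
\[
 3-\dv Z=\frac y2+(1-y)(3-\Delta t)-\frac{5\epsilon}{2(1-\epsilon)}
 \ge e^{-2t_0}\epsilon^{4/5}-\frac{5\epsilon}{2(1-\epsilon)} .
\]
Fix $\epsilon$ so that the right side is positive. Then for all large $\tau$ we have $\tau>t_1$ and $\dv Z\le H$ outside $U_{t_1}$.

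Let $E$ be a minimizer and let $T$ be large. The divergence theorem gives
\[
 P(E)\ge a(T)-\int_{E\setminus U_T}\dv Z,
\]
and the same relation holds with equality for $U_\tau$. Therefore
\begin{equation}\label{eq:calib}
 F_H(E)-F_H(U_\tau)\ge\int_{\hX}(\mathbf 1_E-\mathbf 1_{U_\tau})(H-\dv Z).
\end{equation}
The integrand is nonnegative outside $U_{t_1}$. It is also nonnegative on $U_\tau$, where $\dv Z=\Delta t\ge H$.

On $\{t_1\le t\le\tau\}$ it is at least $-(\Delta t-H)_+$. By the choice of $t_0$, the inequality $\Delta t>H$ forces $\tau-t\le Cc^{-1}e^{-4t}<1$. The region where this happens has volume $O(e^{3\tau}e^{-4\tau})$, and on it $\Delta t-H\le\xi=O(e^{-6\tau})$. This proves \eqref{eq:lower}.
\end{proof}

\section{A monotonicity formula}\label{sec:mono}

A concave function has a second-order Taylor expansion at almost every point. Call $H\in(0,3)$ \emph{regular} if $\cA$ has one at $H$.

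\begin{proposition}\label{prop:key}
Let $H$ be regular and let $E$ minimize $F_H$. Then
\begin{equation}\label{eq:first}
 \cV(E)=\cA'(H),\qquad P(E)=\cA(H)-H\cA'(H),
\end{equation}
and
\begin{equation}\label{eq:second}
 9\kappa\,\cA''(H)\le P(E)-4B,\qquad P(E)\ge\bigl(\tfrac23\bigr)^{3/2}B .
\end{equation}
\end{proposition}

\begin{proof}
Let $\nu$ be the unit normal of $\Sigma=\partial E$ that points into $E$, and let $S$ be the shape operator. For $f\in C^\infty(\Sigma)$, move $\Sigma$ by the normal exponential map of $sf\nu$ to obtain sets $E_s$. Then
\[
 \cV(E_s)=\cV(E)-s\int_\Sigma f+O(s^2).
\]
The first variation of $F_H$ vanishes, so $\operatorname{tr}S=H$. The second variation is
\[
 Q(f)=\int_\Sigma\Bigl(|\nabla f|^2-\bigl(|S|^2+\Ric(\nu,\nu)\bigr)f^2\Bigr)\ge0 .
\]
Since $\Ric=-3g_+$, the Gauss equation reads $R_\Sigma=-6+H^2-|S|^2$. Hence
\begin{equation}\label{eq:Q}
 Q(f)=\int_\Sigma\bigl(|\nabla f|^2+(R_\Sigma+9\kappa)f^2\bigr).
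\end{equation}

Use $E_s$ as a competitor for the parameter $H+s$. For $s$ of either sign,
\[
 \cA(H+s)\le F_H(E_s)+s\cV(E_s)
 =\cA(H)+s\cV(E)+\frac{s^2}2\Bigl(Q(f)-2\int_\Sigma f\Bigr)+o(s^2).
\]
Comparing with the Taylor expansion of $\cA$ gives \eqref{eq:first} and
\begin{equation}\label{eq:barrier}
 \cA''(H)\le Q(f)-2\int_\Sigma f .
\end{equation}

By Lemma \ref{lem:exist} we may apply Lemma \ref{lem:Yamabe} to $\Sigma$, with $B$ as in \eqref{eq:notation}. Since $v^{2/3}B^{1/3}=\kappa B$, \eqref{eq:Q} shows that the resulting function satisfies
\begin{equation}\label{eq:Qpsi}
 0\le Q(\psi)\le-6\kappa B+9\kappa\int_\Sigma\psi^2 .
\end{equation}
Take $f=\psi/(3\kappa)$ in \eqref{eq:barrier}. This gives
\[
 9\kappa\,\cA''(H)\le-6B+\int_\Sigma(9\psi^2-6\psi).
\]
For $x\ge0$,
\[
 2x^6-9x^2+6x+1=(x-1)^2(2x^4+4x^3+6x^2+8x+1)\ge0 .
\]
So the last integral is at most $2\int_\Sigma\psi^6+P(E)=2B+P(E)$. This proves the first inequality in \eqref{eq:second}.

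For the second, \eqref{eq:Qpsi} and H\"older's inequality give
\[
 \tfrac23B\le\int_\Sigma\psi^2\le B^{1/3}P(E)^{2/3}.\qedhere
\]
\end{proof}

Let $\cD'$ denote the right derivative of $\cD$, and define
\[
 D=\cD-H\cD',\qquad m=D\cosh\tau .
\]
Both are right-continuous and locally of bounded variation. At regular values, $D=P(E)-B$ by \eqref{eq:model} and \eqref{eq:first}.

\begin{proposition}\label{prop:mono}
The function $m$ is nondecreasing on $(0,3)$, and $m\to-\frac9{16}K$ as $H\to3$. If $H$ is regular and $E$ minimizes $F_H$, then
\begin{align}
 P(E)&\le v\cosh^3\tau-\tfrac9{16}K\sech\tau,\label{eq:Pbound}\\
 \cV(E)&\ge-v\,\omega(\tau)+\tfrac3{16}K\int_\tau^\infty\sech s\,ds .\label{eq:Vbound}
\end{align}
\end{proposition}

\begin{proof}
By \eqref{eq:model} and \eqref{eq:second},
\begin{equation}\label{eq:ODE}
 \cD''\le\frac{D}{9-H^2}
\end{equation}
at every regular value. The singular part of the measure $\cD''$ is nonpositive, because $\cA$ is concave and $\cA_0$ is smooth. So \eqref{eq:ODE} holds in the sense of distributions. It follows that
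\[
 D'=-H\cD''\ge-\frac{HD}{9-H^2}.
\]
Hence $m=3D/\sqrt{9-H^2}$ is nondecreasing. Let $m_\infty\in(-\infty,\infty]$ be its limit as $H\to3$.

The function $\cD/H$ is locally Lipschitz, with derivative $-D/H^2$, and it tends to $0$ as $H\to3$ by Lemma \ref{lem:asymp}. Regarding $m$ as a function of $\tau$, we obtain
\[
 \frac{\cD}{H}=\int_\tau^\infty\frac{m(s)\sech^3s}{3\tanh^2s}\,ds .
\]
Multiply by $e^{3\tau}$ and let $\tau\to\infty$. The left side tends to $-K/2$ by Lemma \ref{lem:asymp}, and the right side tends to $\frac89m_\infty$. Thus $m_\infty=-\frac9{16}K$. By monotonicity,
\begin{equation}\label{eq:Dbound}
 D\le-\tfrac9{16}K\sech\tau ,
\end{equation}
which gives \eqref{eq:Pbound}.

Since $m_\infty$ is finite, $D\to0$ as $H\to3$. Hence $\cD'=(\cD-D)/H\to0$ as well. Integrate \eqref{eq:ODE} from $H$ to $3$, using \eqref{eq:Dbound} and $dH/(9-H^2)=d\tau/3$. This gives
\[
 \cD'(H)\ge\tfrac3{16}K\int_\tau^\infty\sech s\,ds .
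\]
Since $\cV(E)=\cA'(H)=\cD'(H)-v\,\omega(\tau)$, we obtain \eqref{eq:Vbound}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{The volume inequality}

\begin{proof}[Proof of Theorem \ref{thm:Neumann}]
Combine \eqref{eq:Pbound} with the second inequality in \eqref{eq:second}, and let $H\to0$ through regular values. We get $(2/3)^{3/2}v\le v-\frac9{16}K$.
\end{proof}

Now assume the hypotheses of Theorem \ref{thm:main}, and let $N_1,\dots,N_\ell$ be the components of $M$. We apply the preceding sections to each of them, adding the index $i$ to the notation. To return from the covers $\pi_i:\hX_i\to X$ to $X$, we must show that no volume is counted twice.

\begin{lemma}\label{lem:disjoint}
Fix $H\in(0,3)$, and choose a minimizer $E_i\subset\hX_i$ of $F_H$ for each $i$. Then
\[
 \mu(x)=\sum_{i=1}^\ell\#\bigl(E_i\cap\pi_i^{-1}(x)\bigr)\le1
 \qquad\text{for almost every }x\in X .
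\]
Consequently, $V(X,g_+)\ge\sum_i\cV_i(E_i)$.
\end{lemma}

\begin{proof}
Each $E_i$ is the union of a bounded set and a lifted end. So $\mu$ is bounded, and $\mu=1$ outside a compact subset of $X$. Put
\[
 E_i'=E_i\cap\pi_i^{-1}(\{\mu=1\}).
\]
We claim that
\begin{equation}\label{eq:exchange}
 \sum_iP(E_i')\le\sum_iP(E_i).
\end{equation}

It suffices to compare the push-forwards of the perimeter measures on a small ball $O\subset X$. Only finitely many lifts of $O$ meet the sets $E_i$; say there are $q$ of them. Projecting these intersections gives $q$ sets of finite perimeter in $O$. Their indicator functions form a $BV$ map $u:O\to\{0,1\}^q$. The corresponding map for the sets $E_i'$ is $\Theta\circ u$, where
\[
 \Theta(e)=e\ \text{ if }|e|_1=1,\qquad \Theta(e)=0\ \text{ otherwise},
\]
and $|\cdot|_1$ is the $\ell^1$ norm.

The map $\Theta$ is $1$-Lipschitz for this norm. Indeed, let $e\ne e'$. If both have norm one, their distance is unchanged. Otherwise $|\Theta(e)-\Theta(e')|_1\le1\le|e-e'|_1$.

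Since $u$ takes finitely many values, its derivative is concentrated on its jump set. The sum of the $q$ perimeter measures is $|u^+-u^-|_1\,d\mathcal H^3$ on that set, where $u^\pm$ are the traces of $u$. For the new sets, the sum is $|\Theta(u^+)-\Theta(u^-)|_1\,d\mathcal H^3$. This proves \eqref{eq:exchange}.

Each $E_i'$ is therefore admissible, and
\[
 \sum_iF_H(E_i')\le\sum_iF_H(E_i)-H\int_{\{\mu\ge2\}}\mu .
\]
Since $H>0$ and each $E_i$ is minimizing, $\{\mu\ge2\}$ has measure zero.

For large $T$, each set $E_i\setminus U_{i,T}$ projects into $X_T$. Hence
\[
 \sum_i\vol(E_i\setminus U_{i,T})\le\vol(X_T),
\]
and the last assertion follows from \eqref{eq:V}.
\end{proof}

Take $H$ regular for all of $\cA_1,\dots,\cA_\ell$. By Lemma \ref{lem:disjoint} and \eqref{eq:Vbound},
\[
 V(X,g_+)\ge-\vol(M,h)\,\omega(\tau)+\frac3{16}\int_\tau^\infty\sech s\,ds\int_M|g^{(3)}|^2\,dv_h .
\]
Let $\tau\to0$ through such values. Since $\omega(0)=0$ and $\int_0^\infty\sech s\,ds=\pi/2$, we obtain \eqref{eq:main}.

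\subsection{Rigidity}

Fuchsian manifolds have $V=0$ by \eqref{eq:V}. Conversely, suppose that $V(X,g_+)=0$. Then $g^{(3)}=0$ by \eqref{eq:main}.

Biquard's unique continuation theorem \cite{Biq} states that two Poincar\'e--Einstein metrics on a collar with the same $h$ and $g^{(3)}$ agree near the boundary when written in the form \eqref{eq:FG}. Hence $g_+=dt^2+\cosh^2t\,h$ near infinity. Einstein metrics are real analytic in harmonic coordinates \cite{DK}, so $g_+$ has curvature $-1$ everywhere.

The complete hyperbolic manifolds $\hX_i$ and $N_i\times\mathbb R$ contain the same end, and this end carries the fundamental group of each. They therefore have the same holonomy, and the identification of the ends extends to an isometry.

In $N_i\times\mathbb R$, inequality \eqref{eq:calib} holds with $Z=\nabla t$ for every $\tau>0$. Since $\dv Z=3\tanh t$, it shows that $\{t\ge\tau\}$ is the minimizer. Apply Lemma \ref{lem:disjoint} and let $\tau\to0$. We find that the proper local isometry
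\[
 p:M\times[0,\infty)\longrightarrow X
\]
given by the maps $\pi_i$ is injective on $M\times(0,\infty)$, since an overlap there would have positive measure. By \eqref{eq:V}, the complement of the image of $p$ has volume $V(X,g_+)=0$. This complement is open, so $p$ is onto.

Let $x\in p(M\times\{0\})$. A small ball about $x$ is covered by the images of neighborhoods of the finitely many points of $p^{-1}(x)$, and these images have disjoint interiors. One of them is a half-ball. Hence $p^{-1}(x)$ consists of exactly two points, both in $M\times\{0\}$, and their half-balls meet along a totally geodesic disc.

Exchanging the two points defines a free isometric involution of $M$, and $X$ is obtained from $M\times[0,\infty)$ by gluing with this involution. Since $X$ is connected, either $M$ is connected, or it has two components that are interchanged. In both cases $(X,g_+)$ is Fuchsian. This completes the proof of Theorem \ref{thm:main}.\qed

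\subsection{The obstruction}

\begin{proof}[Proof of Theorem \ref{thm:HT}]
The compactification $r^2g_+$ has totally geodesic boundary. The signature formula \cite{APS,Hit} and conformal invariance give
\[
 \sign(X)+\eta(M,h)=\frac1{12\pi^2}\int_X\bigl(|W^+|^2-|W^-|^2\bigr)\,dv .
\]
Together with \eqref{eq:GB}, this yields
\[
 2\chi(X)-3\,|\sign(X)+\eta(M,h)|\ge\frac3{2\pi^2}\,V(X,g_+).
\]
Now \eqref{eq:HT} follows from \eqref{eq:main}. If the left side vanishes, then $V=0$ and $X$ is Fuchsian. For a Fuchsian manifold $W=0$ and $V=0$, so both terms on the left vanish.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
(1) The manifold $N$ is aspherical and is an oriented boundary. By relative hyperbolization \cite{DJW}, it bounds a compact oriented $\overline X$ in which it is incompressible. Connected sum with $j$ copies of $\mathbb{CP}^2$ preserves incompressibility and increases both $\chi$ and $\sign$ by $j$. So \eqref{eq:HT} fails for all large $j$.

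(2) The boundary consists of two incompressible copies of $N$ with opposite orientations. By Mostow rigidity, their eta invariants cancel. Since $\chi(X)=\chi(Z)-2$ and $\sign(X)=\sign(Z)$, inequality \eqref{eq:HT} fails.

(3) If $\chi(X)\le0$, the left side of \eqref{eq:HT} must vanish.
\end{proof}

\begin{thebibliography}{MWYZ}

\bibitem[AIL]{AIL} K. Akutagawa, M. Ishida and C. LeBrun, \emph{Perelman's invariant, Ricci flow, and the Yamabe invariants of smooth manifolds}, Arch. Math. 88 (2007).

\bibitem[An1]{And01} M. T. Anderson, \emph{$L^2$ curvature and volume renormalization of AHE metrics on 4-manifolds}, Math. Res. Lett. 8 (2001).

\bibitem[An2]{And06} M. T. Anderson, \emph{Canonical metrics on 3-manifolds and 4-manifolds}, Asian J. Math. 10 (2006).

\bibitem[An3]{And08} M. T. Anderson, \emph{Einstein metrics with prescribed conformal infinity on 4-manifolds}, Geom. Funct. Anal. 18 (2008).

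\bibitem[APS]{APS} M. F. Atiyah, V. K. Patodi and I. M. Singer, \emph{Spectral asymmetry and Riemannian geometry I}, Math. Proc. Cambridge Philos. Soc. 77 (1975).

\bibitem[BP]{BP} C. Bavard and P. Pansu, \emph{Sur le volume minimal de $\mathbb R^2$}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

\bibitem[BCG]{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995).

\bibitem[Bi]{Biq} O. Biquard, \emph{Continuation unique \`a partir de l'infini conforme pour les m\'etriques d'Einstein}, Math. Res. Lett. 15 (2008).

\bibitem[Br]{Bray} H. L. Bray, \emph{The Penrose inequality in general relativity and volume comparison theorems involving scalar curvature}, Ph.D. thesis, Stanford, 1997.

\bibitem[BC]{BC} S. Brendle and O. Chodosh, \emph{A volume comparison theorem for asymptotically hyperbolic manifolds}, Comm. Math. Phys. 332 (2014).

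\bibitem[BBB]{BBB} M. Bridgeman, J. Brock and K. Bromberg, \emph{Schwarzian derivatives, projective structures, and the Weil--Petersson gradient flow for renormalized volume}, Duke Math. J. 168 (2019).

\bibitem[CaG]{CaiG} M. Cai and G. J. Galloway, \emph{On the topology and area of higher-dimensional black holes}, Classical Quantum Gravity 18 (2001).

\bibitem[ChG]{CG} S.-Y. A. Chang and Y. Ge, \emph{On the problem of filling by a Poincar\'e--Einstein metric in dimension 4}, arXiv:2509.18430.

\bibitem[DJW]{DJW} M. W. Davis, T. Januszkiewicz and S. Weinberger, \emph{Relative hyperbolization and aspherical bordisms}, J. Differential Geom. 58 (2001).

\bibitem[DK]{DK} D. DeTurck and J. Kazdan, \emph{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981).

\bibitem[FG]{FG} C. Fefferman and C. R. Graham, \emph{Conformal invariants}, Ast\'erisque, hors s\'erie (1985).

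\bibitem[FHS]{FHS} M. Freedman, J. Hass and P. Scott, \emph{Least area incompressible surfaces in 3-manifolds}, Invent. Math. 71 (1983).

\bibitem[Gra]{Gra} C. R. Graham, \emph{Volume and area renormalizations for conformally compact Einstein metrics}, Rend. Circ. Mat. Palermo (2) Suppl. 63 (2000).

\bibitem[GL]{GL} C. R. Graham and J. M. Lee, \emph{Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. 87 (1991).

\bibitem[Gr1]{Gro82} M. Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982).

\bibitem[Gr2]{Gro} M. Gromov, \emph{Four lectures on scalar curvature}, arXiv:1908.10612.

\bibitem[GH]{GH} M. J. Gursky and Q. Han, \emph{Non-existence of Poincar\'e--Einstein manifolds with prescribed conformal infinity}, Geom. Funct. Anal. 27 (2017).

\bibitem[GHS]{GHS} M. J. Gursky, Q. Han and S. Stolz, \emph{An invariant related to the existence of conformally compact Einstein fillings}, Trans. Amer. Math. Soc. 374 (2021).

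\bibitem[GS]{GS} M. J. Gursky and G. Sz\'ekelyhidi, \emph{A local existence result for Poincar\'e--Einstein metrics}, Adv. Math. 361 (2020).

\bibitem[KL]{KL} B. Kleiner and J. Lott, \emph{Notes on Perelman's papers}, Geom. Topol. 12 (2008).

\bibitem[Lo]{Lor} J. Loren, \emph{Sharp Yamabe bounds for spherical three-space forms via four-dimensional Poincar\'e--Einstein compactness}, arXiv:2610.18793.

\bibitem[Ma]{Mag} F. Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.

\bibitem[MWYZ]{MWYZ} L. Mazurowski, T. Wang, X. Yao and X. Zhou, \emph{A Poincar\'e--Einstein Liouville theorem and the Yamabe invariant of lens spaces}, arXiv:2611.08957.

\bibitem[Mo]{Mor} F. Morgan, \emph{Regularity of isoperimetric hypersurfaces in Riemannian manifolds}, Trans. Amer. Math. Soc. 355 (2003).

\bibitem[Pe]{Per} G. Perelman, \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.

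\bibitem[VP]{VP} F. Vargas Pallete, \emph{Continuity of the renormalized volume under geometric limits}, preprint, 2016.

\bibitem[WY]{WY} E. Witten and S.-T. Yau, \emph{Connectedness of the boundary in the AdS/CFT correspondence}, Adv. Theor. Math. Phys. 3 (1999).

\bibitem[Wu]{Wu} N. Wu, \emph{A sharp relative comparison inequality for conformal fill-ins of Poincar\'e--Einstein manifolds}, arXiv:2607.13742.

\end{thebibliography}
\end{document}
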